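\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,amsfonts,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[sc]{mathpazo}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Generic regularity for obstacle problems]{Generic regularity for the thin and the classical obstacle problem in every dimension}
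\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension and for generic boundary data, the free boundary of the thin obstacle problem with a smooth obstacle is a smooth manifold. In particular, the contact set has finitely many components. The same method applies to the classical obstacle problem and proves Schaeffer's conjecture in all dimensions: for an open and dense set of data, the free boundary has no singular points. The main new tool is a rigidity theorem for differences of solutions, which comes from a weighted inequality at the critical homogeneity two.
\end{abstract}

\maketitle
\tableofcontents

\noindent{\footnotesize\textbf{AMS-Subject Classification.} 35R35}

\section{Introduction}

Let $d\ge2$ and $B_1'\coloneqq B_1\cap\{x_d=0\}$, and fix an obstacle $\varphi\in C^\infty(\overline{B_1'})$, extended so as to be independent of $x_d$. We call $g\in C^\infty(\partial B_1)$ admissible if it is even in $x_d$ and $g>\varphi$ on $\partial B_1'$. The solution of the thin obstacle problem with datum $g$ is the minimizer $u$ of
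\begin{equation}\label{e:thin}
\min\Big\{\int_{B_1}|\nabla u|^2\ :\ u\ge\varphi\ \text{ on }B_1',\quad u=g\ \text{ on }\partial B_1\Big\}.
\end{equation}
Its contact set and its set of degenerate points are
\[
K(u)\coloneqq\{x\in B_1': u(x)=\varphi(x)\},\qquad
\cS(u)\coloneqq\{x\in K(u): (u-\varphi)(x+y)=O(|y|^2)\}.
\]
The free boundary is the boundary of $K(u)$ in $B_1'$. Outside $\cS(u)$ it is smooth, and $u$ leaves the obstacle with order $3/2$.

We call a Borel set $\mathcal B$ of data \emph{negligible} if random perturbations almost surely miss it. Precisely, for every $g$ and every sequence $(g_k)$ which has dense span in the space of data and satisfies $\sum_k\|g_k\|_{C^m}<\infty$ for all $m$, we ask that
\[
g+\sum_kt_kg_k\notin\mathcal B\qquad\text{for almost every }(t_k)\in[-1,1]^{\N},
\]
with respect to the product of the uniform probability measures (compare with \cite{HSY}). A property holds \emph{for generic $g$} if it holds on an open and dense set of admissible data whose complement is negligible.

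\begin{theorem}[Generic structure of the contact set in the thin obstacle problem]\label{t:thin}
Let $d\ge2$ and $\varphi\in C^\infty(\overline{B_1'})$. For generic $g$, the solution $u$ of \eqref{e:thin} satisfies $\cS(u)=\emptyset$. In particular, the free boundary is a compact $C^\infty$ manifold of dimension $d-2$, and both $K(u)$ and $B_1'\setminus K(u)$ have finitely many connected components.
\end{theorem}

For $d=2$ and analytic obstacles, the finiteness of the number of components holds for every datum, by a theorem of Lewy \cite{Lewy}. Ferreri, Spolaor and Velichkov \cite{FSV}, whose paper is our starting point, extended this theorem to measurable coefficients, to nonlinear thin two-membrane problems and to Bernoulli problems; see also \cite{DSV,FSV2}. Their quasiconformal methods are confined to the plane. Moreover, as they observe, finiteness fails for obstacles which are only smooth, so in this class one can only hope for a generic statement.

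In higher dimension, Focardi and Spadaro \cite{FoSp} proved that for $\varphi=0$ the free boundary is rectifiable and has locally finite measure. Fern\'andez-Real and Ros-Oton \cite{FR} showed that generically its non-regular part has dimension at most $d-3$. This part was known to be generically empty for $d\le4$, by the works of Fern\'andez-Real and Torres-Latorre \cite{FT} and of Carducci and Colombo \cite{CC}.

\medskip

We now turn to the classical obstacle problem, where this question originated. Let $\Omega\subset\R^d$ be a smooth bounded domain, and let $f\in C^\infty(\overline\Omega)$ and $g\in C^\infty(\partial\Omega)$ be positive. Consider the solution of
\begin{equation}\label{e:classical}
\Delta v=f\,\chi_{\{v>0\}}\quad\text{and}\quad v\ge0\quad\text{in }\Omega,\qquad v=g\quad\text{on }\partial\Omega.
\end{equation}
By Caffarelli's theory \cite{C77,C98}, the free boundary $\partial\{v>0\}\cap\Omega$ is smooth outside the set of singular points, which are the points where $\{v=0\}$ has density zero. The singular set can be very irregular \cite{S77} and can have dimension $d-1$. In 1974 Schaeffer \cite{S74} conjectured that generically it is empty. This was proved by Monneau \cite{M} for $d=2$, and by Figalli, Ros-Oton and Serra \cite{FRS} for $d=3,4$. The case $d=5$ is treated in the recent preprint of Kim \cite{Kim}. We prove the conjecture in every dimension.

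\begin{theorem}[Schaeffer's conjecture]\label{t:schaeffer}
Let $d\ge2$ and let $f\in C^\infty(\overline\Omega)$ be positive. For generic positive $g\in C^\infty(\partial\Omega)$, the solution of \eqref{e:classical} has no singular points, and its free boundary is a compact $C^\infty$ hypersurface.
\end{theorem}

If we perturb the obstacle instead of the boundary datum, no sign condition on its Laplacian is needed.

\begin{theorem}[Generic obstacles]\label{t:obstacles}
Let $d\ge2$. For every $\varphi$ in an open and dense subset of $\{\varphi\in C^\infty(\overline\Omega):\varphi<0\text{ on }\partial\Omega\}$, the solution $u$ of
\[
\min\Big\{\int_\Omega|\nabla u|^2\ :\ u\in H^1_0(\Omega),\quad u\ge\varphi\ \text{ in }\Omega\Big\}
\]
has the following properties: $\Delta\varphi<0$ on $\{u=\varphi\}$, there are no singular points, and $\{u=\varphi\}$ is a compact $C^\infty$ manifold with boundary.
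\end{theorem}

The three theorems follow from one statement about differences of solutions. Given an open set $U\subset\R^d$, a closed set $T$ and $\delta\ge0$, we denote by $\cW(U,T,\delta)$ the class of functions $w\in H^1_{\rm loc}(U)$ such that, in the sense of distributions,
\begin{equation}\label{e:class}
\Delta w^\pm\ge-\delta|x|\quad\text{in }U\qquad\text{and}\qquad|\Delta w|\le\delta|x|\quad\text{in }U\setminus T.
\end{equation}
Here $w^\pm=\max\{\pm w,0\}$. The typical example is the difference of two solutions whose contact sets lie in $T$. We also set
\[
\mathcal Q\coloneqq\operatorname{span}\{x_1x_d,\dots,x_{d-1}x_d\}.
\]

\begin{theorem}[Rigidity for differences of solutions]\label{t:rigidity}
Let $d\ge2$ and $\alpha\in(0,1]$. There are $\eps_0(d),\eps_1(d,\alpha)\in(0,1/2)$ with the following property. Let $r>0$ and $\delta_j\to0$, and suppose that
\[
w_j\in\cW(B_r,T,\delta_j),\qquad w\in\cW(\R^d,T,0),\qquad w_j\to w\quad\text{in }L^2(B_r).
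\]
Then $w\equiv0$ in each of the following two cases.
\begin{enumerate}[\rm(a)]
\item $T=\{\dist(x,L)\le\eps_0|x|\}$ for a linear subspace $L$ of dimension $d-2$; each $w_j$ is $O(|x|^2)$ at the origin; and $w=O(|x|)$ at infinity.\smallskip
\item $T=\{|x|\le1,\ |x_d|\le\eps_1|x|^{1+\alpha}\}$; each $w_j$ is $O(|x|^{2+\alpha})$ at the origin; and $w=q+O(|x|)$ at infinity, for some $q\in\mathcal Q$.
\end{enumerate}
The bounds at the origin are not required to be uniform in $j$.
\end{theorem}

The arguments of \cite{M,FRS,FR,FT,CC} use a single monotone parameter and a Sard-type estimate, in which orders of vanishing have to compensate for the dimension. We use several parameters, as in Thom's transversality theorem. For a smooth function, the conditions $v=0$ and $\nabla v=0$ are $d+1$ equations in $d$ unknowns, and they have no solution once a generic affine function is added to $v$. This count only needs first order information, and we reproduce it as follows:
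\begin{itemize}
\item near a singular point, the role of the affine functions is played by solutions of the linearized problem with slow growth, which we realize as variations of the data through a Runge approximation;
\item if two data which differ by such a variation both produce a singular point, we center the two solutions at these points and subtract them; Theorem \ref{t:rigidity} then shows that the variation is a Lipschitz function of the position of the singular point (and of its normal direction, when there is one);
\item the space of variations has one dimension more than the space of positions, so the bad variations form a null set.
\end{itemize}

The delicate part is case (b) of Theorem \ref{t:rigidity}, which is borderline. Consider the even homogeneous harmonic functions in the complement of a cone $K\subset\{x_d=0\}$, vanishing on $K$. Whatever $K$ is, the first $d$ of them have degree at most $2$, and all the others have degree at least $2$. We need these two groups not to mix when $K$ changes arbitrarily from one scale to the next. This is what the inequality in Proposition \ref{p:weighted} provides. Because of it, we need neither a classification nor the uniqueness of the blow-ups of order higher than two.

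Some of the ingredients have a history. The sign of $w\Delta w$ for differences of solutions is the basis of the monotonicity formulas in \cite{M,GP,FS}. Counting Jacobi fields according to their growth is a known approach to generic regularity for minimal submanifolds with isolated singularities \cite{LW,CLW}. Weighted positivity via the Mellin transform is a method of Maz'ya, applied to the fractional Laplacian in \cite{E}.

\begin{remark}
In the dimensions that they cover, \cite{FRS,FT,CC} prove regularity for almost every member of \emph{every} strictly monotone one-parameter family. We do not obtain this, since our perturbations change sign. We also leave open the analogue of Theorem \ref{t:thin} for the nonlinear problems of \cite{FSV}. The harmonic thin two-membrane problem is covered, because the difference of the two sheets solves \eqref{e:thin} with $\varphi=0$.
\end{remark}

\section{Proof of Theorem \ref{t:rigidity}}

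Let $w\in\cW(U,T,\delta)$ and $A\Subset A'\Subset U$. The mean value inequality, the Caccioppoli inequality and the positivity of the measures $\Delta w^\pm+\delta|x|$ give
\begin{equation}\label{e:local}
\sup_A|w|+\|\nabla w\|_{L^2(A)}+|\Delta w|(A)\le C(A,A')\big(\|w\|_{L^2(A')}+\delta\big).
\end{equation}
All suprema are essential suprema.

\subsection{Contact sets close to a subspace of codimension two}

\begin{lemma}\label{l:decay}
There are dimensional constants $\eps_0$ and $C$ such that the following holds. If $T$ is as in case {\rm(a)}, $w\in\cW(B_{2\rho},T,\delta)$ and $w=O(|x|^{3/2})$ at the origin, then
\[
\sup_{B_\rho}\frac{|w|}{|x|^{3/2}}\le C\Big(\rho^{-3/2}\sup_{B_{2\rho}}|w|+\delta\rho^{3/2}\Big).
\]
\end{lemma}

\begin{proof}
We may fix $L$ and take $\rho=1$. If the claim fails, there are $w_j$ and $\delta_j$ satisfying the assumptions with $\eps_0=1/j$ and such that
\[
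\infty>M_j\coloneqq\sup_{B_1}\frac{|w_j|}{|x|^{3/2}}>j\Big(\sup_{B_2}|w_j|+\delta_j\Big).
\]
Choose $r_j\le1$ with $\sup_{B_{r_j}}|w_j|\ge\frac12M_jr_j^{3/2}$. Then $r_j\to0$. The functions $\bar w_j(x)\coloneqq w_j(r_jx)/(M_jr_j^{3/2})$ satisfy $|\bar w_j|\le|x|^{3/2}$ in $B_{1/r_j}$, and \eqref{e:class} with $\delta=1/j$.

By \eqref{e:local}, a subsequence converges in $L^2_{\rm loc}(\R^d)$ to a function $\bar w$ which is harmonic outside $L$ and bounded by $|x|^{3/2}$. Since $L$ has zero capacity, $\bar w$ is harmonic in $\R^d$, and therefore $\bar w\equiv0$. Now \eqref{e:local} gives $\sup_{B_1}|\bar w_j|\to0$, which contradicts the choice of $r_j$.
\end{proof}

We can now prove case (a). Applying Lemma \ref{l:decay} to $w_j$ with $\rho=r/4$, and using \eqref{e:local}, we get in the limit that $w=O(|x|^{3/2})$ at the origin. Thus the lemma applies to $w$ itself, with $\delta=0$. Letting $\rho\to\infty$ we obtain $w\equiv0$.

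\subsection{Contact sets close to a hyperplane}

Let $\Sp\coloneqq\partial B_1$. We work on the cylinder $\R\times\Sp$, and we set $A_m\coloneqq[m,m+1]\times\Sp$. To a function $w$ we associate
\[
W(s,\omega)\coloneqq e^{-2s}w(e^s\omega).
\]
Then $(\Delta w)(e^s\omega)=\cL W$, where
\[
\cL\coloneqq\partial_s^2+b\,\partial_s+\Delta_\Sp+2d,\qquad b\coloneqq d+2.
\]
The corresponding energy density is
\[
\mathbf e(W)\coloneqq|\partial_sW|^2+|\nabla_\omega W|^2-2d\,W^2.
\]
Its integral has no sign, because of the spherical harmonics of degree $0$ and $1$. The next proposition shows that it is non-negative when $\cL W$ is supported on $\{\omega_d=0\}$.

We call $(\theta,\psi)$ a \emph{test pair} if $\theta\in C^1(\R)$, $\psi$ is Lipschitz on $\Sp$, and
\[
|\theta|+|\theta'|\le1+|s|,\qquad\|\psi\|_{L^2(\Sp)}\le1,\qquad|\psi(\omega)|\le|\omega_d|^{1/2}\quad\text{for }|\omega_d|\le\tfrac12.
\]
We set
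\[
\cE(Y)\coloneqq\sup\big\{|\langle\cL Y,\theta(s)\psi(\omega)\rangle|\ :\ (\theta,\psi)\text{ is a test pair}\big\}.
\]

\begin{proposition}\label{p:weighted}
There are dimensional constants $c,C>0$ such that, if $\|Y\|_{H^1(A_m)}$ decays exponentially as $|m|\to\infty$, then
\[
c\int_{\R\times\Sp}|\partial_sY|^2\le\int_{\R\times\Sp}\mathbf e(Y)+C\,\cE(Y)\big(\cE(Y)+\|Y\|_{H^1(A_3)}\big).
\]
\end{proposition}

The proof is in Appendix \ref{s:appendix}. To deduce case (b), we glue $w_j$ near the origin to $w$ near infinity.

Let $W_j$ and $W$ correspond to $w_j$ and $w$. We may assume that $s_0\coloneqq\log r\le0$. By \eqref{e:class}, in $\{s<s_0\}$ we have $\cL W_j^\pm\ge-\delta_je^s$ and
\[
|\cL W_j|\le\delta_je^s\quad\text{outside}\quad\mathcal T\coloneqq\{s\le0,\ |\omega_d|\le\eps_1e^{\alpha s}\}.
\]
The same holds for $W$ on the whole cylinder, with $0$ in place of $\delta_j$.

Fix two smooth functions $\chi,\beta:\R\to[0,1]$, with $\chi=1$ for $s\le s_0-3$ and $\chi=0$ for $s\ge s_0-2$, and with $\beta=0$ for $s\le1$ and $\beta=1$ for $s\ge2$. We regard $q$ as a function on $\Sp$ and write $\|q\|=\|q\|_{L^2(\Sp)}$. Define
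\[
U_j\coloneqq W+\chi\,(W_j-W),\qquad Y_j\coloneqq U_j-\beta q,\qquad N_j^2\coloneqq\|q\|^2+\int_{\R\times\Sp}|\partial_sY_j|^2.
\]
By the assumptions at $0$ and at infinity, and by \eqref{e:local}, the norms $\|Y_j\|_{H^1(A_m)}$ decay exponentially. In particular, $N_j$ is finite.

We will show that $N_j\to0$. Below, $C$ depends only on $d$ and $\alpha$, while $o(1)$ denotes quantities which vanish as $j\to\infty$, at a rate that may depend on $r$ and $w$.

\medskip\noindent\emph{Step 1. Size of $U_j$.}
For $s\ge2$ the function $Y_j=W-q$ corresponds to a harmonic function with at most linear growth, which we expand in spherical harmonics. A coefficient of degree $k\ge2$ is a multiple of $e^{-(d+k)s}$. The coefficients of degree $0$ and $1$ lie in a fixed finite-dimensional space of exponentially decaying functions. Hence $\int_{\{s>2\}}Y_j^2\le C\int_{\{s>2\}}|\partial_sY_j|^2$. Interior estimates and integration in $s$ give
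\begin{equation}\label{e:size}
\|Y_j\|_{H^1(A_3)}\le CN_j\qquad\text{and}\qquad\|U_j(s,\cdot)\|_{L^2(\Sp)}\le C(1+|s|)^{1/2}N_j\quad\text{for all }s.
\end{equation}

\medskip\noindent\emph{Step 2. The error term.}
Let $\zeta_j\coloneqq W_j-W$. Then $\zeta_j\to0$ in $L^2(\{s_0-4<s<s_0\})$, and
\[
\cL U_j=\mu_j+2\chi'\partial_s\zeta_j+(\chi''+b\chi')\zeta_j,\qquad\text{where}\quad\mu_j\coloneqq\chi\,\cL W_j+(1-\chi)\,\cL W.
\]
After an integration by parts in $s$, the terms containing $\zeta_j$ contribute $o(1)$ to $\cE(U_j)$.

The measure $\mu_j$ is supported in $\{s\le0\}$. Outside $\mathcal T$ it is bounded by $\delta_je^s$, so this part also contributes $o(1)$. The function $U_j$ differs by $o(1)$ in $L^2$ from $W_j$ on $\{s<s_0-1\}$, and from $W$ on $\{s>s_0-4\}$. Thus the rescaled estimate \eqref{e:local}, together with \eqref{e:size}, gives
\[
|\mu_j|(A_m)\le C(1+|m|)^{1/2}N_j+o(1)\qquad\text{uniformly in }m\le0.
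\]
On $A_m\cap\mathcal T$ every test pair satisfies $|\theta\psi|\le C\eps_1^{1/2}(1+|m|)e^{\alpha m/2}$. Summing over the integers $m\le0$, we get $\cE(U_j)\le C\eps_1^{1/2}N_j+o(1)$.

Since $q$ vanishes on the equator, $(1,cq/\|q\|)$ is a test pair for a dimensional $c>0$, unless $q=0$. Since $(\Delta_\Sp+2d)q=0$, we have $\langle\cL Y_j,q\rangle=0$ and $\cL(\beta q)=(\beta''+b\beta')q$. It follows that $\langle\cL U_j,q\rangle=b\|q\|^2$, and so
\begin{equation}\label{e:error}
\|q\|+\cE(Y_j)\le C\,\cE(U_j)\le C\eps_1^{1/2}N_j+o(1).
\end{equation}

\medskip\noindent\emph{Step 3. The energy.}
Let $\phi=\phi(s)\ge0$ be smooth and compactly supported in $\{s<s_0\}$. Testing the inequalities $\cL W_j^\pm\ge-\delta_je^s$ with $\phi W_j^\pm$ and adding them, we find
\[
\int\phi\,\mathbf e(W_j)\le\frac12\int(\phi''-b\phi')W_j^2+\delta_j\int\phi\,e^s|W_j|.
\]
By the decay of $W_j$ at $-\infty$, we can take $\phi=\chi^2$.

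In the corresponding inequality for $W$ we take $\phi=(1-\chi^2)(1-\beta(s-M))$, and we let $M\to\infty$. Since $W(s,\cdot)\to q$, the cut-off at infinity produces the term $\frac b2\|q\|^2$. Here the integrals are taken first over $\Sp$; note that $\int_\Sp\mathbf e(W)=\int_\Sp\mathbf e(W-q)$ decays exponentially.

When we add the two inequalities, the terms with derivatives of $\chi$ cancel up to $o(1)$. Using \eqref{e:size}, we obtain
\[
\int\Big(\chi^2\,\mathbf e(W_j)+(1-\chi^2)\,\mathbf e(W)\Big)\le\frac b2\|q\|^2+o(1)(1+N_j).
\]
The left-hand side equals $\int\mathbf e(U_j)+o(1)$. Indeed, the two integrands coincide outside $\{s_0-3\le s\le s_0-2\}$. On this set $\zeta_j\to0$ strongly in $L^2$ and, by \eqref{e:local}, weakly in $H^1$. Hence both integrals over this set are equal to $\int\big(\mathbf e(W)+\chi^2|\nabla\zeta_j|^2\big)+o(1)$.

Finally, using again that $(\Delta_\Sp+2d)q=0$, we have
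\[
\int\mathbf e(Y_j)=\int\mathbf e(U_j)-\int\big(2\beta'q\,\partial_sY_j+(\beta'q)^2\big)\le\int\mathbf e(U_j)+C\|q\|N_j.
\]
Together with \eqref{e:error}, this gives
\begin{equation}\label{e:energy}
\int\mathbf e(Y_j)\le C\eps_1^{1/2}N_j^2+o(1)(1+N_j).
\end{equation}

\medskip\noindent\emph{Step 4. Conclusion.}
Proposition \ref{p:weighted}, \eqref{e:size}, \eqref{e:error} and \eqref{e:energy} imply
\[
N_j^2\le C\eps_1^{1/2}N_j^2+o(1)(1+N_j).
\]
We choose $\eps_1$ so that $C\eps_1^{1/2}\le1/2$. Then $N_j\to0$, and $U_j\to0$ in $L^2_{\rm loc}$ by \eqref{e:size}. Since also $U_j\to W$ in $L^2_{\rm loc}$, we conclude that $w\equiv0$.\qed

\section{Proof of Theorems \ref{t:thin}, \ref{t:schaeffer} and \ref{t:obstacles}}

\subsection{A common formulation}
Let $D$ be either $\Omega$ or $\Omega\cap\{x_d=0\}$. Given smooth data $p=(f,g)$, let $v^p$ be the solution of
\[
\min\Big\{\int_\Omega\Big(\tfrac12|\nabla v|^2+fv\Big)\ :\ v\ge0\ \text{ on }D,\quad v=g\ \text{ on }\partial\Omega\Big\},
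\]
and let $K^p\coloneqq\{x\in D:v^p(x)=0\}$. The three theorems correspond to the following cases.
\begin{itemize}
\item[(T)] Here $\Omega=B_1$ and $D=B_1'$. The function $f$ is fixed, even, and vanishes on $D$, while $g$ varies among the even functions which are positive on $\partial B_1'$. Problem \eqref{e:thin} takes this form with $v=u-\varphi+\frac12x_d^2\Delta\varphi$ and $f=\frac12x_d^2\Delta^2\varphi$.\smallskip
\item[(C)] Here $D=\Omega$, the function $f>0$ is fixed, and $g>0$ varies. This is \eqref{e:classical}.\smallskip
\item[(O)] Here $D=\Omega$, and both $f$ and $g$ vary, subject to $g>0$ and to $|f|+|\nabla f|>0$ on $\overline\Omega$. The problem of Theorem \ref{t:obstacles} takes this form with $v=u-\varphi$, through the isomorphism $\varphi\mapsto(-\Delta\varphi,-\varphi|_{\partial\Omega})$. The condition on $f$ is open and, by Sard's theorem, dense.
\end{itemize}
In each case the data form an open subset $\mathcal O$ of an affine space, modelled on a separable Fr\'echet space $\mathcal P$ of variations $\dot p=(\dot f,\dot g)$. In cases (T) and (C) we have $\dot f=0$.

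In case (O) we have $f>0$ on $K^p$, as observed in \cite{CR}. Indeed, $v^p$ is strictly superharmonic, hence positive, in $\{f<0\}$. At a point of $K^p\cap\{f=0\}$ the set $\{f<0\}$ has an interior tangent ball, so the Hopf lemma would give $\nabla v^p\ne0$ at a minimum point of the $C^1$ function $v^p$.

We will use the following known results.
\begin{enumerate}[\rm(K1)]
\item The function $v^p$ is continuous and $\Delta v^p\le f$, with equality outside $K^p$. It is the least supersolution with boundary value $g$ which is non-negative on $D$. Locally uniformly in $p$, the set $K^p$ stays away from $\partial\Omega$ and $v^p$ is Lipschitz. In cases (C) and (O), $v^p\in C^{1,1}$.\smallskip

\item Let $\cS^p\subset K^p$ be the set of degenerate points in case (T), and the set of singular points in cases (C) and (O). Near every free boundary point outside $\cS^p$, the set $K^p$ is a $C^\infty$ domain in $D$. See \cite{ACS,CSS,JN} for (T), and \cite{C77,KN} for (C) and (O).\smallskip

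\item If $p_j\to p$, $x_j\in\cS^{p_j}$ and $x_j\to x$, then $x\in\cS^p$. In case (T) this holds because the frequency formula gives $|v^p(x+y)|\le C|y|^2$ at degenerate points, with a locally uniform constant \cite{CSS,GP}. In the other cases it is the stability of regular points \cite{C98,M}.\smallskip

\item At every $x\in\cS^p$ one of the following expansions holds.
\begin{enumerate}[\rm(I)]
\item $v^p(x+y)=P(y)+o(|y|^2)$, where $P$ is a quadratic form whose restriction to the linear span of $D$ is non-negative and has a kernel of dimension at most $d-2$.
\item $v^p(x+y)=\frac12f(x)(e\cdot y)^2+O(|y|^{2+\alpha})$, for some $\alpha>0$ and $e\in\Sp$.
\end{enumerate}
In case (T), where $f(x)=0$, these are the points of frequency equal to $2$ and larger than $2$; see \cite[Part 2]{GP}. At a degenerate point in the relative interior of $K^p$, (II) follows from Taylor's formula. In cases (C) and (O), the second order expansion is proved in \cite{C98,M}. The power rate in (II) is due to Figalli and Serra \cite{FS} for constant $f$; see \cite{FZ} for smooth positive $f$.
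\end{enumerate}

Let $v,v'$ be two local solutions with the same $D$ and with right-hand sides $f,f'$. The open set $\{v>v'\}$ does not meet the contact set of $v$, so $\Delta(v-v')\ge f-f'$ there. Hence
\begin{equation}\label{e:difference}
\Delta(v-v')^\pm\ge-|f-f'|.
\end{equation}
By the maximum principle, $p\mapsto v^p$ is Lipschitz with values in $L^\infty(\Omega)$, for the norm $\|f\|_{C^0}+\|g\|_{C^2}$. It is also locally Lipschitz with values in $H^1(\Omega)$, by the Caccioppoli inequality in the interior and the linear equation near $\partial\Omega$. Finally, $p\mapsto v^p(x)$ is convex for every $x$, because convex combinations of supersolutions are supersolutions.

By (K3), the set
\[
\mathcal B\coloneqq\{p\in\mathcal O:\cS^p\neq\emptyset\}
\]
is relatively closed. In view of (K2), the three theorems follow once we show that $\mathcal B$ is negligible. Indeed, the sequence in the definition can be taken arbitrarily small, so a negligible set has empty interior. From now on we fix an absolutely summable sequence $(\dot p_k)$ in $\mathcal P$ whose span $\mathcal P_0$ is dense.

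\subsection{The linearized problem}
Fix $p\in\mathcal O$ and write $K=K^p$. For $\dot p\in\mathcal P$, let $J\dot p\in H^1(\Omega)$ be the solution of
\[
\Delta(J\dot p)=\dot f\ \text{ in }\Omega\setminus K,\qquad J\dot p=0\ \text{ quasi-everywhere on }K,\qquad J\dot p=\dot g\ \text{ on }\partial\Omega.
\]
The operator $J$ is linear and continuous.

Let $\mathcal D$ be the set of those $p\in\mathcal O$ at which the convex function $\Psi(p)\coloneqq\int_\Omega v^p$ has a partial derivative in every direction $\dot p_k$. For each $k$, the set where this derivative does not exist is Borel, and it meets every line parallel to $\dot p_k$ in a countable set.

The next lemma is a variant of Mignot's differentiability theorem \cite{Mi}, with a moving base point.

\begin{lemma}\label{l:linearization}
Let $p\in\mathcal D$ and $\dot p\in\mathcal P_0$. If $p_j\to p$, $h_j\to\dot p$ in $\mathcal P$ and $t_j\downarrow0$, then
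\[
\frac{v^{p_j+t_jh_j}-v^{p_j}}{t_j}\to J\dot p\qquad\text{in }L^2(\Omega).
\]
\end{lemma}

\begin{proof}
The quotients $Q_t\coloneqq(v^{p+t\dot p}-v^p)/t$ are non-decreasing in $t$ and bounded in $L^\infty\cap H^1$. Let $Q_-\le Q_+$ be their limits as $t\uparrow0$ and $t\downarrow0$. A convex function of finitely many variables which has all its partial derivatives at a point is differentiable there. Thus $\int Q_-=\int Q_+$, and so $Q_-=Q_+\eqqcolon Q$.

On $K$ we have $Q_t\ge0$ for $t>0$ and $Q_t\le0$ for $t<0$. These inequalities pass to weak $H^1$ limits quasi-everywhere, so $Q=0$ quasi-everywhere on $K$. A compact subset of $\Omega\setminus K$ does not meet $K^{p+t\dot p}$ for small $t$. Therefore $Q=J\dot p$.

By the Lipschitz estimate, we may replace $h_j$ with $\dot p$. For small fixed $t>0$ and large $j$, convexity gives
\[
\frac{v^{p_j}-v^{p_j-t\dot p}}{t}\le\frac{v^{p_j+t_j\dot p}-v^{p_j}}{t_j}\le\frac{v^{p_j+t\dot p}-v^{p_j}}{t}.
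\]
We conclude by letting first $j\to\infty$ and then $t\downarrow0$.
\end{proof}

We next show that local solutions of the linearized problem come, approximately, from variations of the data. The proof is the duality argument of Lax \cite{Lax}.

\begin{lemma}\label{l:runge}
Let $x_0\in K$ and $\overline{B_R(x_0)}\subset\Omega$. There is $r\in(0,R)$ with the following property. Let $w\in H^1(B_R(x_0))$ be harmonic outside $K$ and vanish quasi-everywhere on $K$; in case {\rm(T)}, let it also be even. Then $w$ is a limit in $L^2(B_r(x_0))$ of functions $J\dot p$, with $\dot p\in\mathcal P$ and $\dot f=0$ in $B_r(x_0)$.
\end{lemma}

\begin{proof}
All balls are centered at $x_0$. Let $F\in L^2(B_r)$, even in case (T), be orthogonal to all these functions $J\dot p$. We have to prove that $\int Fw=0$.

Extend $F$ by zero, and let $\phi\in H^1_0(\Omega\setminus K)$ solve $\Delta\phi=F$ in $\Omega\setminus K$. By Green's formula,
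\[
0=\int F\,J\dot p=\int_\Omega\phi\,\dot f+\int_{\partial\Omega}\dot g\,\partial_\nu\phi.
\]
We claim that $\phi=0$ a.e. outside $B_{R/2}$, provided that $r$ is small, independently of $F$. The claim gives $\phi\in H^1_0(B_R\setminus K)$, and then $\int Fw=-\int\nabla\phi\cdot\nabla w=0$, as required.

In case (O) the claim holds because $\dot f$ is arbitrary outside $\overline{B_r}$. In the other two cases we get $\partial_\nu\phi=0$ on $\partial\Omega$. By unique continuation, $\phi$ vanishes in every component of $\Omega\setminus(K\cup\overline{B_r})$ which reaches $\partial\Omega$. In case (T) there are no other components.

In case (C), let $G$ be a component with $\partial G\subset K\cup\partial B_r$. Let $y\in G$ and $c\coloneqq\frac1{2d}\min f$. The function $v^p(x)-c|x-y|^2$ is subharmonic in $G$ and positive at $y$. Hence it is positive at some $x\in\partial G$, which must lie on $\partial B_r$. Since $v^p\le Cr^2$ on $\partial B_r$, we get $c|x-y|^2\le Cr^2$. Thus $G\subset B_{C'r}$, with $C'$ independent of $r$, and the claim follows.
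\end{proof}

\subsection{Transversality}
We organize the singular points into countably many closed sets $Z\subset\mathcal X\times\mathcal O$. Here $\mathcal X$ is the manifold of positions $z$, and we denote its dimension by $N$:
\[
\begin{array}{lll}
\text{case (T), types (I) and (II):}&z=x\in\mathcal X=B_1',&N=d-1;\\
\text{cases (C) and (O), type (I):}&z=x\in\mathcal X=\Omega,&N=d;\\
\text{cases (C) and (O), type (II):}\quad&z=(x,e)\in\mathcal X=\Omega\times\Sp,\quad&N=2d-1.
\end{array}
\]
Let $k\ge1$ be an integer. In both definitions below we require that $\dist(x,\partial\Omega)\ge2/k$, and that the inequalities hold for all $|y|\le1/k$.
\begin{enumerate}[\rm(I)]
\item For $L$ in a countable dense family of $(d-2)$-dimensional subspaces, $Z_{k,L}$ is the set of pairs $(z,p)$ such that $|v^p(x+y)|\le k|y|^2$ and
\[
v^p(x+y)\ge|y|^2/k\qquad\text{whenever}\quad x+y\in D\quad\text{and}\quad\dist(y,L)\ge\eps_0|y|.
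\]
\item $Z_k$ is the set of pairs $(z,p)$ such that
\[
\big|v^p(x+y)-\tfrac12f(x)(e\cdot y)^2\big|\le k|y|^{2+2/k}.
\]
In case (T) the quadratic term is absent.
\end{enumerate}
By (K4), $\mathcal B$ is contained in the union of the projections of these sets on $\mathcal O$.

\begin{proposition}\label{p:transversality}
Let $Z$ be one of the sets above, and let $(z_0,p_0)\in Z$ with $p_0\in\mathcal D$. There are an injective linear map $\Theta:\R^{N+1}\to\mathcal P_0$, an open neighborhood $\mathcal U$ of $(z_0,p_0)$ and a constant $C$ such that
\begin{equation}\label{e:lipschitz}
(z,p),\ (z',p+\Theta a)\in Z\cap\mathcal U\qquad\Longrightarrow\qquad|a|\le C|z-z'|.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $x_0=0$ and, when $z$ includes a direction, that $e_0=e_d$. We write $K=K^{p_0}$, and we let $J$ be the linearized operator at $p_0$.

\medskip\noindent\emph{Step 1. Normalization.}
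For $(z,p)$ near $(z_0,p_0)$ we set
\[
v_{z,p}(y)\coloneqq\kappa\,v^p(x+O_zy),\qquad f_{z,p}(y)\coloneqq\kappa\,f(x+O_zy).
\]
Here $\kappa=1$ in case (T) and $\kappa=1/f(x)$ otherwise; we denote by $\kappa_0$ its value at $(z_0,p_0)$. When $z=(x,e)$, $O_z$ is a rotation depending smoothly on $e$, with $O_ze_d=e$ and $O_{z_0}=I$. In the other cases $O_z=I$. The functions $v_{z,p}$ are local solutions with a common constraint set, and $f_{z,p}(0)$ does not depend on $(z,p)$.

Suppose in addition that $(z,p)\in Z$. For type (I), the contact set of $v_{z,p}$ in $\overline{B_{1/k}}$ lies in
\[
T\coloneqq\{\dist(y,L)\le\eps_0|y|\},
\]
and we take $R=1/k$. For type (II) it lies in $\{|y_d|\le C_0|y|^{1+\alpha}\}$, where $\alpha=1/k$ and $C_0$ is independent of $(z,p)$. We then choose $R\le1/k$ with $C_0R^\alpha\le\eps_1(d,\alpha)$, and we set
\[
T\coloneqq\{|y|\le R,\ |y_d|\le\eps_1R^{-\alpha}|y|^{1+\alpha}\}.
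\]
For both types, $T$ contains the contact sets in $\overline{B_R}$, and it is a dilation of the corresponding set in Theorem \ref{t:rigidity}.

\medskip\noindent\emph{Step 2. Solutions with slow growth.}
We define a space $\mathcal V$ of harmonic polynomials. In case (T) it consists of the even affine functions. In cases (C) and (O) it consists of all affine functions for type (I), and of their sums with the elements of $\mathcal Q$ for type (II). In every case $\dim\mathcal V=N+1$, and we identify $\mathcal V$ with $\R^{N+1}$.

Let $K_R\coloneqq K\cap\overline{B_R}$. For $a\in\mathcal V$ and $d\ge3$, let $w_a$ be the polynomial $a$ minus the finite energy solution of the exterior Dirichlet problem with datum $a$ on $K_R$, vanishing at infinity. For $d=2$ we take $w_a=a$ if $K_R$ has zero capacity. Otherwise, we subtract the bounded solution of the exterior problem when $a(0)=0$, and we associate to the constant $1$ the Green function with pole at infinity.

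The map $a\mapsto w_a$ is linear and injective. Each $w_a\in H^1_{\rm loc}(\R^d)$ is harmonic outside $K_R\subset T$ and vanishes quasi-everywhere on $K_R$. Hence $w_a^\pm$ are subharmonic and $w_a\in\cW(\R^d,T,0)$. Moreover, $w_a$ has the behavior at infinity required in Theorem \ref{t:rigidity}.

Let $r$ be given by Lemma \ref{l:runge}. Since $\mathcal P_0$ is dense and infinite-dimensional, for every $m\ge1$ there is an injective linear map $\Theta_m:\R^{N+1}\to\mathcal P_0$ such that
\begin{equation}\label{e:theta}
\|J\Theta_ma-w_a\|_{L^2(B_r)}+\|\dot f\|_{C^1(B_r)}\le\frac{|a|}m,\qquad\text{where }(\dot f,\dot g)=\Theta_ma.
\end{equation}

\medskip\noindent\emph{Step 3. One of the maps $\Theta_m$ satisfies \eqref{e:lipschitz}.}
Suppose not, and fix $m$. Then there are two sequences $(z_j,p_j)$ and $(z_j',p_j')$ in $Z$, both converging to $(z_0,p_0)$, such that
\[
p_j'=p_j+t_j\Theta_ma_j,\qquad|a_j|=1,\qquad t_j>0,\qquad|z_j-z_j'|=o(t_j).
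\]
Since $\Theta_m$ is injective, $t_j\to0$. We may assume that $a_j\to a^m$. In $B_{r/2}$, consider
\[
w_{m,j}\coloneqq\frac{v_{z_j',p_j'}-v_{z_j,p_j}}{\kappa_0\,t_j},\qquad F_{m,j}\coloneqq\frac{f_{z_j',p_j'}-f_{z_j,p_j}}{\kappa_0\,t_j}.
\]
The maps $z\mapsto v_{z,p}\in L^\infty$ and $z\mapsto f_{z,p}\in C^1$ are Lipschitz, uniformly for $p$ near $p_0$. Thus, replacing $z_j'$ with $z_j$ changes $w_{m,j}$ and $F_{m,j}$ by $o(1)$ in these norms. By \eqref{e:theta}, replacing $p_j'$ with $p_j$ changes $\kappa$ by at most $Ct_j/m$. Lemma \ref{l:linearization} and \eqref{e:theta} now give
\[
\limsup_{j\to\infty}\Big(\|w_{m,j}-w_{a^m}\|_{L^2(B_{r/2})}+\|F_{m,j}\|_{C^1(B_{r/2})}\Big)\le\frac Cm,
\]
with $C$ independent of $m$.

Since $F_{m,j}(0)=0$, Step 1 and \eqref{e:difference} show that $w_{m,j}\in\cW(B_{r/2},T,2C/m)$ for large $j$. By the definition of $Z$, at the origin $w_{m,j}$ is $O(|y|^2)$ for type (I). For type (II) it is $O(|y|^{2+\alpha})$, because the quadratic terms of the two normalized solutions cancel.

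Finally, we choose $j=j(m)$ large, and we pass to a subsequence along which $a^m\to a$, with $|a|=1$. Then $w_{m,j(m)}\to w_a$ in $L^2(B_{r/2})$. Theorem \ref{t:rigidity}, applied after a dilation, gives $w_a\equiv0$. This is a contradiction.
\end{proof}

\subsection{Conclusion}
Let $Z$, $\mathcal U$ and $\Theta$ be as in Proposition \ref{p:transversality}, and let $\mathcal B'$ be the projection of $Z\cap\mathcal U$ on $\mathcal O$. The positions $z$ occurring in $Z$ range in a compact set, so $\mathcal B'$ is a countable union of closed sets.

Fix any $p$. By \eqref{e:lipschitz}, the set $\{(z,a):(z,p+\Theta a)\in Z\cap\mathcal U\}$ is the graph of a Lipschitz map $z\mapsto a$, defined on a subset of the $N$-dimensional manifold $\mathcal X$. Therefore
\[
\{a\in\R^{N+1}:p+\Theta a\in\mathcal B'\}\quad\text{has Lebesgue measure zero.}
\]

By separability, countably many neighborhoods $\mathcal U$ cover $Z\cap(\mathcal X\times\mathcal D)$. Recall also the description of $\mathcal O\setminus\mathcal D$ given before Lemma \ref{l:linearization}. We conclude that $\mathcal B$ is covered by countably many Borel sets, each of which is Lebesgue null on all translates of some non-trivial finite-dimensional subspace of $\mathcal P_0$.

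Such a subspace lies in the span of finitely many $\dot p_k$. By Fubini's theorem, for every $p$ the sum $p+\sum_kt_k\dot p_k$ almost surely misses each of these sets. Thus $\mathcal B$ is negligible, which proves Theorems \ref{t:thin}, \ref{t:schaeffer} and \ref{t:obstacles}.\qed

\appendix

\section{A weighted inequality at homogeneity two}\label{s:appendix}

In this appendix we prove Proposition \ref{p:weighted}. For $\xi\in\R$ and $V,\psi\in H^1(\Sp;\C)$ we set
\[
\fa_\xi(V,\psi)\coloneqq\int_\Sp\Big(\nabla V\cdot\nabla\bar\psi+(\xi^2-2d)V\bar\psi\Big),\qquad
\fb_\xi(V,\psi)\coloneqq\fa_\xi(V,\psi)-ib\xi\int_\Sp V\bar\psi.
\]
The form $\fb_\xi$ represents $-\cL$ after the Fourier transform in $s$, and $\fa_\xi$ is its Hermitian part.

Let $X\subset H^1(\Sp;\C)$ be the space of functions of the form
\[
h_0(\omega_d)+\sum_{i=1}^{d-1}\omega_i\,h_i(|\omega_d|).
\]
It is a sum of isotypic components for the action of $O(d-1)\times O(1)$, so the orthogonal projection on $X$ commutes with $\Delta_\Sp$. Moreover, $X$ contains all spherical harmonics of degree $0$ and $1$.

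Let $X_0\subset X$ consist of the functions which vanish on the equator $\Sp'\coloneqq\Sp\cap\{\omega_d=0\}$. Lipschitz functions are dense in $X_0$. By the one-dimensional Sobolev inequality,
\begin{equation}\label{e:holder}
|\psi(\omega)|\le C|\omega_d|^{1/2}\|\psi\|_{H^1}\qquad\text{for}\quad\psi\in X_0\quad\text{and}\quad|\omega_d|\le\tfrac12.
\end{equation}
Finally, we set $\xi_0\coloneqq2\sqrt d$ and
\[
H_\xi\coloneqq\{V\in X:\fb_\xi(V,\psi)=0\text{ for all }\psi\in X_0\}.
\]
Thus $V\in X$ belongs to $H_\xi$ exactly when $|x|^{2+i\xi}V(x/|x|)$ is harmonic in $\{x_d\ne0\}$.

\subsection{Positivity on harmonic functions}

\begin{lemma}\label{l:gamma}
There is $c(d)>0$ such that $\fa_\xi(V,V)\ge c\,\xi^2\|V\|_{H^1}^2$ for all $|\xi|\le\xi_0$ and $V\in H_\xi$.
\end{lemma}

\begin{proof}
The odd part of $V$ depends only on $\omega_d$, and it solves the eigenvalue equation on the whole sphere with eigenvalue $2d-\xi^2+ib\xi$. This number is real only for $\xi=0$, and there is no odd spherical harmonic of degree $2$ which depends only on $\omega_d$. Hence $V$ is even.

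Separating variables, we find that $H_\xi$ is spanned by the $d$ functions
\[
V=P_\ell(\omega)\ {}_2F_1\big(A,B;A+B+\tfrac12;1-\omega_d^2\big),\qquad A\coloneqq\frac{\ell-2-i\xi}2,\quad B\coloneqq\frac{\ell+d+i\xi}2,
\]
where either $\ell=0$ and $P_0=1$, or $\ell=1$ and $P_1\in\{\omega_1,\dots,\omega_{d-1}\}$. These functions are bounded in $H^1$ for $|\xi|\le\xi_0$, and by symmetry they are orthogonal for $\fa_\xi$. It is therefore enough to show that $\fa_\xi(V,V)\ge c\xi^2$ for each of them. By conjugation and continuity, we may take $0<\xi\le\xi_0$.

By Gauss' connection formula, as $\omega_d\to0$ the hypergeometric factor equals
\[
\sqrt\pi\,\Gamma\big(\ell+\tfrac{d-1}2\big)\big(\gamma-\nu|\omega_d|\big)+O(\omega_d^2),\qquad
\gamma\coloneqq\frac1{\Gamma(A+\frac12)\Gamma(B+\frac12)},\quad\nu\coloneqq\frac2{\Gamma(A)\Gamma(B)}.
\]
Integrating by parts on the two hemispheres, we get
\[
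\fa_\xi(V,V)=\re\fb_\xi(V,V)=c_{d,\ell}\re(\nu\bar\gamma),\qquad\text{with }c_{d,\ell}>0.
\]
As a function of the real variable $\xi$, the product $\nu\gamma$ vanishes only at $0$, and there to first order. Thus $|\nu\gamma|\ge c\xi$.

It remains to estimate the argument of $\nu/\gamma$. Let $\rho(z)\coloneqq\Gamma(z+\frac12)/\Gamma(z)$. By the reflection formula,
\[
\frac\nu\gamma=2\rho(A)\rho(B)=2\tan(\pi A)\,\rho\big(\tfrac12-A\big)\,\rho(B).
\]
The factor $\tan(\pi A)$ equals $-i\tanh(\pi\xi/2)$ for $\ell=0$ and $-i\coth(\pi\xi/2)$ for $\ell=1$. In both cases its argument is $-\pi/2$.

The points $\frac12-A$ and $B$ lie in the open first quadrant. For such a point $z$, Euler's product formula gives
\[
\arg\rho(z)=\sum_{k\ge0}(-1)^k\arg\big(z+\tfrac k2\big).
\]
This is an alternating series with decreasing terms, so
\[
0<\arg z-\arg\big(z+\tfrac12\big)<\arg\rho(z)<\arg z<\frac\pi2.
\]
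Consequently $\arg(\nu/\gamma)=\vartheta-\frac\pi2$, with $c\xi\le\vartheta\le\pi-c$. We conclude that
\[
\re(\nu\bar\gamma)=|\nu\gamma|\sin\vartheta\ge c\xi^2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{p:weighted}}
Write $\cE=\cE(Y)$ and $\widehat Y(\xi)=\int e^{-i\xi s}Y(s,\cdot)\,ds$. This is a smooth function of $\xi$ with values in $H^1(\Sp;\C)$. We decompose $\widehat Y=V+V^\perp$, where $V$ is the projection on $X$. By Plancherel's identity,
\[
2\pi\int\mathbf e(Y)=\int_\R\Big(\fa_\xi(V,V)+\fa_\xi(V^\perp,V^\perp)\Big)\,d\xi.
\]
Since $V^\perp$ only contains harmonics of degree at least $2$, and by the choice of $\xi_0$, we have
\begin{equation}\label{e:easy}
\begin{aligned}
\fa_\xi(V^\perp,V^\perp)&\ge\xi^2\|V^\perp\|_{L^2}^2&&\text{for all }\xi,\\
\fa_\xi(V,V)&\ge\|\nabla V\|_{L^2}^2+\tfrac12\xi^2\|V\|_{L^2}^2&&\text{for }|\xi|\ge\xi_0.
\end{aligned}
\end{equation}

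\medskip\noindent\emph{Step 1. Correction to a harmonic function.}
For $|\xi|\le\xi_0$, consider on $X$ the form
\[
\fc_\xi(V',\psi)\coloneqq\fb_\xi(V',\psi)+\int_{\Sp'}V'\bar\psi.
\]
It is coercive up to a compact perturbation, and we claim that its kernel is trivial. An element $V'$ of the kernel lies in $H_\xi$. Since $\re\fc_\xi(V',V')=0$, Lemma \ref{l:gamma} shows that $V'=0$ on $\Sp'$. Then $V'$ solves the eigenvalue equation on the whole sphere. Being even, it has zero Cauchy data on $\Sp'$, and so $V'=0$. By the Fredholm alternative, $\fc_\xi$ is invertible, and its inverse depends smoothly on $\xi$.

Let $\Pi_0:X\to X_0$ be the $H^1$-orthogonal projection, and define $G(\xi)\in X$ by
\[
\fc_\xi(G(\xi),\psi)=\fb_\xi(V(\xi),\Pi_0\psi)\qquad\text{for all }\psi\in X.
\]
Then $V-G\in H_\xi$. For Lipschitz $\psi\in X_0$ we have $\fb_\xi(V(\xi),\psi)=-\langle\cL Y,e^{-i\xi s}\bar\psi\rangle$. By \eqref{e:holder} and the definition of $\cE$, this quantity and its derivative in $\xi$ are bounded by $C\cE\|\psi\|_{H^1}$. Hence
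\begin{equation}\label{e:G}
\|G(\xi)\|_{H^1}+\|\partial_\xi G(\xi)\|_{H^1}\le C\cE\qquad\text{for }|\xi|\le\xi_0.
\end{equation}
We now expand
\[
\fa_\xi(V,V)=\fa_\xi(V-G,V-G)+2\re\fa_\xi(V,G)-\fa_\xi(G,G).
\]
By \eqref{e:G}, we have $|\fa_\xi(V,G(\xi))-\fa_0(V,G(0))|\le C\cE|\xi|\,\|V\|_{H^1}$. Lemma \ref{l:gamma} and Young's inequality give
\begin{equation}\label{e:low}
\fa_\xi(V,V)\ge c\,\xi^2\|V\|_{H^1}^2+2\re\fa_0(V,G(0))-C\cE^2\qquad\text{for }|\xi|\le\xi_0.
\end{equation}

\medskip\noindent\emph{Step 2. The cross term.}
Set
\[
M^2\coloneqq\int_{|\xi|\le\xi_0}\xi^2\|V\|_{H^1}^2\,d\xi+\int_{|\xi|>\xi_0}\|V\|_{H^1}^2\,d\xi,\qquad\eta(\xi)\coloneqq\int_3^4e^{i\xi s}\,ds.
\]
The function $\frac1{2\pi}\int\eta V\,d\xi$ is the projection on $X$ of $\int_3^4Y\,ds$. Since $|1-\eta|\le C|\xi|$ and $|\eta|\le2/|\xi|$, the Cauchy--Schwarz inequality gives
\[
\Big\|\int_{|\xi|\le\xi_0}V\,d\xi\Big\|_{H^1}\le C\big(M+\|Y\|_{H^1(A_3)}\big).
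\]
Integrating \eqref{e:easy} and \eqref{e:low} in $\xi$, we obtain
\[
\int\mathbf e(Y)\ge cM^2+c\int|\partial_sY|^2-C\cE\big(M+\|Y\|_{H^1(A_3)}\big)-C\cE^2.
\]
One more application of Young's inequality concludes the proof.\qed

\end{document}
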